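\documentclass{amsart}
\usepackage{fullpage,amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
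\newcommand{\ind}{\operatorname{ind}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Frob}{\operatorname{Frob}}

\title{Ihara's lemma for the mod $p$ cohomology of $\GL_3$ over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ihara's lemma for the locally symmetric spaces of $\GL_3$ over $\Q$: at a non-Eisenstein maximal ideal, every irreducible $\GL_3(\Q_\ell)$-subrepresentation of the mod $p$ cohomology in degree $2$ is generic. The primes $\ell\neq p$, the level and the weight are arbitrary, and the classes need not lift to characteristic zero. We deduce a level raising theorem for torsion classes, and we prove a version for completed cohomology when $\ell=p$. The main global ingredient is a non-vanishing theorem for the restriction of modular symbols from $\GL_3$ to $\GL_2$, with prescribed vectors at finitely many primes.
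\end{abstract}

\maketitle

\section*{Introduction}

Ribet's level raising theorem \cite{ribet} and Wiles's passage from minimal to non-minimal modularity lifting \cite{wiles} both rest on Ihara's lemma \cite{ihara}. In the language of representation theory, the lemma says that every irreducible $\GL_2(\Q_\ell)$-subrepresentation of the non-Eisenstein mod $p$ cohomology of modular curves is generic, i.e., has a Whittaker model.

Clozel, Harris and Taylor \cite[Conj.~B]{CHT} conjectured the same genericity for definite unitary groups of any rank. This paper concerns the corresponding problem for $\GL_n$ itself, in the lowest degree in which cusp forms contribute to cohomology. This is the setting of Calegari--Geraghty \cite{CG}. For $n\geqslant3$ the locally symmetric spaces are not algebraic varieties, and a torsion class has no Fourier expansion from which a Whittaker functional could be read off.

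We solve the problem for $\GL_3$ over $\Q$. Let $k=\overline{\F}_p$, let $\ell$ be a prime, let $K^\ell\subset\GL_3(\A_f^\ell)$ be an open compact subgroup, and let $E$ be a finite dimensional smooth $k$-representation of $K^\ell$, for instance a Serre weight if $\ell\ne p$. Writing $Y_K$ for the $5$-dimensional locally symmetric space of level $K$, we put
\[
\rH^i(K^\ell,E)=\varinjlim_{K_\ell}\rH^i(Y_{K_\ell K^\ell},E).
\]
To a maximal ideal $\fm$ of the spherical Hecke algebra occurring in this space, Scholze \cite{scholze} attaches a semisimple representation $\rho_\fm:\Gal_\Q\to\GL_3(k)$. One calls $\fm$ \emph{non-Eisenstein} if $\rho_\fm$ is irreducible. The localization at $\fm$ is then concentrated in degrees $2$ and $3$.

\begin{theorem}\label{t:main}
Let $\fm$ be non-Eisenstein.
\begin{enumerate}
\item If $\ell\neq p$, then every irreducible $\GL_3(\Q_\ell)$-subrepresentation of $\rH^2(K^\ell,E)_\fm$ is generic, and so is every irreducible quotient of $\rH^3(K^\ell,E)_\fm$.
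\item If $\ell=p$, then $\Hom_{\GL_3(\Q_p)}(\pi,\rH^2(K^p,E)_\fm)=0$ whenever $\pi$ is a smooth character, or is induced from a smooth character of a maximal parabolic subgroup.
\end{enumerate}
\end{theorem}

It follows that the translates of an eigenclass at a good prime satisfy no linear relations beyond the Hecke relations.

\begin{corollary}\label{c:raising}
Assume that $p$ is odd, that $\ell\neq p$ and that $\fm$ is non-Eisenstein. Let $\phi\in\rH^2(K^\ell,E)_\fm$ be a non-zero class fixed by $\GL_3(\Z_\ell)$, on which the spherical Hecke algebra at $\ell$ acts by a character $\lambda$. Then the $\GL_3(\Q_\ell)$-span of $\phi$ is the universal unramified module $k[\GL_3(\Q_\ell)/\GL_3(\Z_\ell)]\otimes_\lambda k$. In particular, the generic constituent of the unramified principal series attached to $\lambda$ embeds in $\rH^2(K^\ell,E)_\fm$.
\end{corollary}

For example, if $p\nmid|\GL_3(\F_\ell)|$ and the Hecke polynomial of $\phi$ at $\ell$ has roots $a,a\ell,a\ell^2$, then an unramified twist of the Steinberg representation occurs at $\fm$.

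Beyond modular curves, Ihara's lemma was proved for Shimura curves, under various hypotheses, by Diamond--Taylor \cite{DT} and Manning--Shotton \cite{MS}. Cases of the conjecture for unitary groups are due to Boyer \cite{boyer1,boyer2} and Yang \cite{yang}. These works use the geometry of Shimura varieties. In the absence of a Shimura variety, the closest results are those of Klosin \cite{klosin} and Calegari--Venkatesh \cite[\S4.1]{CV} for arithmetic hyperbolic $3$-manifolds. There the lowest degree is $1$, so the congruence subgroup property can be used. We know of no earlier result in any case of $\GL_n$ with $n\geqslant3$ that covers torsion classes.

Our proof compares two properties of the restriction of a class from $\GL_3$ to $\GL_2$. If the class generates a non-generic representation at $\ell$, then its restriction cannot be deformed to high order along unramified twists at $\ell$ (\S\ref{s:degenerate}). On the other hand, a tame norm relation (\S\ref{s:euler}) produces such deformations from auxiliary primes $d\equiv1\pmod{p^n}$, provided the Rankin--Selberg Euler factor at $d$ is invertible. To obtain a contradiction we need the restriction to be non-zero, with enough control on the resulting modular form to make that Euler factor invertible. Both are supplied by Theorem~\ref{t:restriction}.

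Several of these tools have a history. The restriction map is the one behind the relative modular symbols of Kazhdan--Mazur--Schmidt \cite{KMS}, which we express through the symbols of Ash--Rudolph \cite{AR}. For $\GL_2$, symbols subject to congruence conditions were used to detect cohomology classes by Stevens \cite{stevens}. Our deformations are elements of group rings in the style of Mazur--Tate \cite{MT} and Kriz--Nordentoft \cite{KN}. Tame norm relations for $\GL_n\times\GL_{n+1}$ appear in the theory of Euler systems (see \cite{LS}); we prove directly the weak form that we need. Finally, the order of a global unit modulo auxiliary primes is already central to Serre's solution of the congruence subgroup problem for $\SL_2$ \cite{serre}.

\begin{remark}
Theorem~\ref{t:restriction} uses that the lowest cuspidal degree for $\SL_3$ equals its rational rank. This fails for $\SL_n$ with $n\geqslant4$, and we make no claim for those groups.
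\end{remark}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Degenerate representations restricted to $\GL_2$}\label{s:degenerate}

The goal of this section is a rigidity property of maps from a degenerate representation of $\GL_3$ to an admissible representation of $\GL_2$.

Let $q$ be a prime, $G=\GL_3(\Q_q)$ and $H=\GL_2(\Q_q)$, embedded in $G$ by $h\mapsto\diag(h,1)$. Representations are smooth, with coefficients in $k$. Compact induction, written $\ind$, and Jacquet modules are unnormalized. We put
\[
t_1=\diag(q,1,1),\qquad t_2=\diag(1,q,1),\qquad t_3=\diag(1,1,q),\qquad s=t_1t_2,
\]
so that $s$ is central in $H$. Let $N\subset G$ be the upper unipotent subgroup and $N_2=N\cap H$. Let $U$ and $U'$ be the unipotent radicals of the standard parabolic subgroups of types $(2,1)$ and $(1,2)$, and let $D\subset H$ consist of the matrices with last row $(0,1)$. We write $\iota(g)={}^tg^{-1}$.

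Suppose for the moment that $q\ne p$, and fix a character $\psi:\Q_q\to k^\times$ with kernel $\Z_q$. For a representation $V$ of $G$, let $\Wh(V)$ and $W(V)$ be its twisted $N$-coinvariants for the characters $n\mapsto\psi(n_{12}+n_{23})$ and $n\mapsto\psi(n_{23})$ respectively. An irreducible $V$ is generic if $\Wh(V)\neq0$. The space $W(V)$ is a quotient of $V_{U'}$, and $D$ acts on it through $D/N_2$. The Bernstein--Zelevinsky filtration (\cite[\S3]{BZ}, and \cite[III.1]{vigneras} over $k$), restricted to $H$, consists of subspaces $V^0\subset V^1\subset V$ with
\begin{equation}\label{eq:BZ}
V/V^1=V_U,\qquad V^1/V^0\cong\ind_D^HW(V),\qquad V^0\cong(\ind_{N_2}^H\psi)\otimes\Wh(V).
\end{equation}

We now allow $q=p$ again.

\begin{definition}
A representation $\pi$ of $H$ is \emph{thin} if, possibly after twisting $\pi$ by $\iota$, there are a representation $W$ of $D/N_2$ and an $H$-map $\ind_D^HW\to\pi$ such that $t_1$ is annihilated by a non-zero polynomial on $W$, and $s$ is annihilated by a non-zero polynomial on the cokernel.
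\end{definition}

As $t_1$ and $s$ are invertible, these polynomials can be taken with non-zero constant term.

\begin{lemma}\label{l:thin}
The following representations of $G$ are finitely generated, and their restrictions to $H$ are thin:
\begin{enumerate}
\item the irreducible non-generic representations, if $q\neq p$;
\item the characters, and the representations induced from a character of a maximal parabolic subgroup, for any $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $\pi^0=0$ in \eqref{eq:BZ}. The Jacquet modules $\pi_U$ and $\pi_{U'}$ have finite length \cite[II.5]{vigneras}, and $s$ and $t_1$ are central in the respective Levi subgroups. The polynomials exist by Schur's lemma.

For a character take $W=0$. Up to twisting by $\iota$, an induced representation as in (2) is the space of locally constant sections of an equivariant line bundle on the projective plane of row vectors $(x:y:z)$. It is generated by one section supported on a small ball. The open $H$-orbit is given by $z\ne0$ and $(x,y)\neq(0,0)$, and the stabilizer of $(0:1:1)$ is $D$. The sections with compact support in this orbit form $\ind_D^H$ of a character, which is trivial on $N_2=[D,D]$. The complement consists of two closed orbits, and $s$ acts by a scalar on the sections over each of them.
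\end{proof}

We describe generators of $\ind_D^HW$. The last row identifies $D\backslash H$ with $\Q_q^2\smallsetminus\{0\}$. For $m\geqslant1$ let $J_m=1+q^mM_2(\Z_q)$, so that $DJ_m$ corresponds to the ball $(0,1)+q^m\Z_q^2$. If $w\in W$ is fixed by $D\cap J_m$, let $f_{w,m}$ be the $J_m$-invariant function supported on $DJ_m$ with $f_{w,m}(1)=w$. Cutting supports into small balls shows that the $f_{w,m}$ generate $\ind_D^HW$.

Let $t=t_1^{-1}$. Then $J_mtJ_m$ is the disjoint union of the cosets $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)tJ_m$ for $c\in q^m\Z_q/q^{m+1}\Z_q$. The function $tf_{w,m}$ is supported on $q^{m+1}\Z_q\times(1+q^m\Z_q)$ and takes the value $tw$ at $1$. Summing over $c$ gives
\begin{equation}\label{eq:U}
[J_mtJ_m]f_{w,m}=f_{tw,m}.
\end{equation}

\begin{proposition}\label{p:rigid}
Let $r:\pi\to A$ be a map of representations of $H$, with $\pi$ thin and $A$ admissible. Suppose that for infinitely many integers $M\geqslant 1$ there is a $k$-linear map
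\[
F_M:\pi\to A\otimes k[z]/(z-1)^M
\]
which reduces to $r$ modulo $z-1$ and satisfies $F_M(hv)=z^{\val\det h}\,hF_M(v)$ for all $h\in H$ and $v\in\pi$. Then $r=0$.
\end{proposition}

\begin{proof}
The statement is invariant under twisting by $\iota$ and replacing $z$ by $z^{-1}$, so we may assume given a map $\ind_D^HW\to\pi$ as in the definition.

Call $v\in\pi$ \emph{negligible} if there is a constant $c$ such that $F_M(v)$ is divisible by $(z-1)^{M-c}$ for all our integers $M>c$. Negligible vectors form an $H$-stable subspace on which $r$ vanishes.

We have the following criterion. Let $v$ be fixed by an open compact subgroup $J\subset H$, and let $T=[JhJ]$ with $e=\val\det h\neq0$. If $b(T)v$ is negligible for some $b\in k[X]$ with $b(0)\neq0$, then $v$ is negligible. Indeed, $F_M(v)$ lies in $A^J\otimes k[z]/(z-1)^M$, and
\[
F_M(b(T)v)=b(z^eT)F_M(v).
\]
The determinant of $b(z^eT)$ on the finite dimensional space $A^J$ is a polynomial in $z^e$ with non-zero constant term. It therefore vanishes at $z=1$ to a finite order, which does not depend on $M$. Multiplying by the adjugate matrix proves the criterion.

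Choose $b$ with $b(0)\ne0$ and $b(t)=0$ on $W$. By \eqref{eq:U} we have $b([J_mtJ_m])f_{w,m}=0$, so the image of $f_{w,m}$ in $\pi$ is negligible. Hence so is the whole image of $\ind_D^HW$. A second application of the criterion, with $h=s$, shows that every vector of $\pi$ is negligible.
\end{proof}

\section{Rankin--Selberg Euler factors as traces}\label{s:euler}

We keep the notation of \S\ref{s:degenerate} and assume $q\neq p$. We show that the square of an Euler factor moves a spherical vector into the bottom step of \eqref{eq:BZ}, where it becomes a trace from a smaller level.

\subsection{The local statements}

For $\GL_n(\Q_q)$, let $T_i$ be the spherical Hecke operator of $\diag(q,\dots,q,1,\dots,1)$, with $i$ entries equal to $q$. The \emph{Hecke polynomial} is
\begin{equation}\label{eq:hecke}
\sum_{i=0}^n(-1)^iq^{i(i-1)/2}T_iX^{n-i}.
\end{equation}
Let $J=\GL_2(\Z_q)$ and let $\cH=k[T,s^{\pm1}]$ be the spherical Hecke algebra of $H$, where $T=[Jt_1J]$. We factor its Hecke polynomial formally as
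\[
X^2-TX+qs=(X-x_1)(X-x_2).
\]
Let $V$ be a representation of $G$ generated by a $\GL_3(\Z_q)$-fixed Hecke eigenvector $\varphi$, with Hecke polynomial $P\in k[X]$. We define two elements of $\cH$ by
\begin{equation}\label{eq:R}
R=P(qx_1)P(qx_2),\qquad R'=P(x_1)P(x_2).
\end{equation}

\begin{theorem}\label{t:local}
With this notation, the following hold.
\begin{enumerate}
\item Let $\kappa:\Z_q^\times\to\Delta$ be a finite quotient and let $J^\kappa\subset J$ be the kernel of $\kappa\circ\det$. There is $\xi\in V^{J^\kappa}$ such that $R^2\varphi=\sum_{u\in J/J^\kappa}u\xi$.
\item If $\Wh(V)=0$, then $R^2\varphi=(R')^2\varphi=0$.
\item If $V^1=0$, then $P(X)\varphi=(X-qx_1)(X-qx_2)(X-as^{-1})\varphi$, where $a\in k^\times$ is the eigenvalue of $T_3$.
\end{enumerate}
\end{theorem}

The proof is given in \S\ref{ss:proof-local}. We will also need vectors with a prescribed character.

\begin{lemma}\label{l:vectors}
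Let $\theta:\Z_q^\times\to k^\times$ be a smooth character.
\begin{enumerate}
\item If $\Wh(V)\neq0$, then $J$ acts by $\theta\circ\det$ on some non-zero vector of $V$.
\item If $\Wh(V)=0$ and $V^1\neq0$, then the centre $\Z_q^\times$ of $J$ acts by $\theta$ on some non-zero vector of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use the function $nh\mapsto\psi(n)\theta(\det h)$, supported on $N_2J$, in a copy of $\ind_{N_2}^H\psi$. In (2) we have $V^1=\ind_D^HW(V)$. For $w\neq0$ and $m$ large, take $\sum\theta(a)^{-1}a\cdot f_{w,m}$, where $a$ runs over $(\Z/q^m\Z)^\times$. The sum is non-zero because its terms have disjoint supports.
\end{proof}

\subsection{Hecke polynomials on Jacquet modules}

\begin{lemma}\label{l:jacquet}
Let $\bar\varphi$ be the image of $\varphi$ in $V_U$. Then
\[
P(X)\bar\varphi=(X-qx_1)(X-qx_2)(X-t_3)\bar\varphi .
\]
Moreover $P(q^2t_1)=0$ on $V_{U'}$, and hence on $W(V)$.
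\end{lemma}

\begin{proof}
Using block upper triangular coset representatives, one finds that $T_1,T_2,T_3$ act on $\bar\varphi$ as
\[
qT+t_3,\qquad q^2s+Tt_3,\qquad st_3 .
\]
Thus \eqref{eq:hecke} acts as $(X^2-qTX+q^3s)(X-t_3)$, which is the first claim.

Let $T'$ and $s'$ be the analogues of $T$ and $s$ for the lower right block. On the image of $\varphi$ in $V_{U'}$ the three operators act as
\[
q^2t_1+T',\qquad qt_1T'+s',\qquad t_1s' ,
\]
so \eqref{eq:hecke} acts as $(X-q^2t_1)(X^2-T'X+qs')$. Hence $P(q^2t_1)$ kills this image. By the Iwasawa decomposition the image generates $V_{U'}$ under the Levi subgroup, in which $t_1$ is central.
\end{proof}

\subsection{Proof of Theorem \ref{t:local}}\label{ss:proof-local}

The first identity of Lemma~\ref{l:jacquet} gives (3), because $t_3$ acts on $V$ as $as^{-1}$. It also shows that $R\bar\varphi=0$, i.e., that $R\varphi\in V^1$.

A $J$-invariant function $f\in\ind_D^HW(V)$ is determined by the sequence $f(t_2^n)$, $n\in\Z$. Since $N_2$ acts trivially on $W(V)$, we have
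\[
(Tf)(t_2^n)=qt_1f(t_2^n)+f(t_2^{n+1}),\qquad (sf)(t_2^n)=t_1f(t_2^{n+1}).
\]
So $\cH$ acts on these sequences by $x_1\mapsto qt_1$ and $x_2\mapsto y$, where $y$ is the shift. In particular $R$ acts as $P(q^2t_1)P(qy)$, which is zero by Lemma~\ref{l:jacquet}. We conclude that
\begin{equation}\label{eq:bottom}
R^2\varphi\in V^0 .
\end{equation}

By \eqref{eq:BZ} we may view $R^2\varphi$ as a $J$-invariant function on $H$ which transforms by $\psi$ under $N_2$. Extend $\kappa$ to $\Q_q^\times$ by $\kappa(q)=1$, and let $\xi\in V^0$ be the product of this function with the characteristic function of $\ker(\kappa\circ\det)$. The translates of this kernel by $J/J^\kappa$ partition $H$, which proves (1).

If $\Wh(V)=0$, then $R^2\varphi=0$ by \eqref{eq:bottom}. The twist of $V$ by $\iota$ also has no Whittaker coinvariants. This twist replaces the roots $\alpha_i$ of $P$ by $q^2/\alpha_i$, and replaces $x_j$ by $q/x_j$. Hence $\varphi$ is killed by the square of $\prod_{i,j}(q^2/x_j-q^2/\alpha_i)$, which is $R'$ times a unit of $\cH$. This proves (2).\qed

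\section{Modular symbols and genericity}\label{s:global}

We first describe the cohomology by modular symbols and prove the non-vanishing of their restriction. We then combine it with the local results.

From now on $G=\GL_3$ and $H=\GL_2$ denote algebraic groups over $\Q$, embedded as before. We write $\omega$ for the mod $p$ cyclotomic character and $\Frob_q$ for an arithmetic Frobenius. Dirichlet characters are viewed as characters of $\A_f^\times/\Q_{>0}=\widehat\Z^\times$, and as characters of $\Gal_\Q$ through the cyclotomic character.

\subsection{The cohomological setup}\label{ss:setup}

For $n\in\{2,3\}$ and $K\subset\GL_n(\A_f)$ open compact, let
\[
Y_K=\GL_n(\Q)^+\backslash\big(\SL_n(\R)/\mathrm{SO}(n)\times\GL_n(\A_f)/K\big),
\]
where $+$ indicates positive determinant.

Let $\St_2$ be the group of divisors of degree zero on $\mathbb{P}^1(\Q)$, and put $[a,b]=(b)-(a)$. Let $\cB$ be the Tits building of $G(\Q)$, i.e., the incidence graph of lines and planes in $\Q^3$, and let $\St_3=\rH_1(\cB,\Z)$. For distinct lines $a,b$, let $\{a,b\}$ be the path from $a$ to $b$ through the plane $a+b$, and put $\{a,a\}=0$. We set
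\[
[a,b,c]=\{a,b\}+\{b,c\}+\{c,a\}\in\St_3 .
\]

Let $\cM_n$ be the space of functions $\phi:\St_n\times\GL_n(\A_f)\to k$ which are additive in the first variable, invariant under the diagonal left action of $\GL_n(\Q)^+$, and right invariant under some open subgroup. The group $\GL_n(\A_f)$ acts on it by right translation. The Borel--Serre bordification of the symmetric space is contractible, and its boundary has the homotopy type of the Tits building \cite[\S8]{BS}. This gives Hecke equivariant identifications
\begin{equation}\label{eq:BS}
\rH^{n-1}_c(Y_K,E)=(\cM_n\otimes E)^K
\end{equation}
for neat $K$ and finite dimensional smooth representations $E$ of $K$. In particular $\cM_n$ is admissible.

Let $e_1,e_2,e_3$ be the standard basis of $\Q^3$. The rule $[a,b]\mapsto[a,b,e_3]$ defines an $H(\Q)$-map $\St_2\to\St_3$. We obtain an $H(\A_f)$-equivariant restriction map
\[
\res:\cM_3\to\cM_2,\qquad(\res\phi)([a,b],h)=\phi([a,b,e_3],h).
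\]

Let $S$ be a finite set of primes containing $p$ and $\ell$, outside of which the level is $G(\Z_q)$ and acts trivially on $E$. The ideal $\fm$ is a maximal ideal of the spherical Hecke algebra over $k$ away from $S$. We use the following known facts.
\begin{enumerate}
\item[(A)] The representation $\rho=\rho_\fm$ is continuous and unramified outside $S$. For $q\notin S$, the characteristic polynomial of $\rho(\Frob_q)$ is the Hecke polynomial \eqref{eq:hecke} modulo $\fm$ \cite[\S V.4]{scholze}.
\item[(B)] The map $\rH^i_c(Y_K,E)\to\rH^i(Y_K,E)$ becomes an isomorphism after localization at a non-Eisenstein ideal \cite[\S4]{NT}.
\item[(C)] To a system of Hecke eigenvalues in $\cM_2^K$, Eichler--Shimura theory attaches a semisimple representation $\sigma:\Gal_\Q\to\GL_2(k)$ in the same way. It is unramified at every prime $q\ne p$ with $H(\Z_q)\subset K$.
\end{enumerate}

\subsection{Non-vanishing of the restriction}

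The point of the next theorem is that the class is not moved at the primes dividing the level.

\begin{theorem}\label{t:restriction}
Let $L\geqslant3$ and let $K(L)\subset G(\widehat\Z)$ be the principal congruence subgroup of level $L$. Suppose that $\phi\in\cM_3^{K(L)}$ has non-zero image in $\rH^2(Y_{K(L)},k)$. Then there is $g\in G(\A_f)$, with $g_q=1$ for all $q\mid L$, such that $\res(g\phi)\neq0$.
\end{theorem}

\begin{proof}
The components of $Y_{K(L)}$ are represented by elements $h\in H(\widehat\Z)$. Each has fundamental group $\Gamma=\ker(\SL_3(\Z)\to\SL_3(\Z/L\Z))$. Choose $h$ such that $\phi_h=\phi(\,\cdot\,,h)\in\Hom_\Gamma(\St_3,k)$ has non-zero image in $\rH^2(\Gamma,k)$.

For a connected graph $Z$ with an action of $\Gamma$, with cone $CZ$, the homology of the pair $(CZ,Z)$ is $\rH_1(Z,\Z)$, placed in degree $2$. Equivariant cohomology therefore gives a map
\[
\delta_Z:\Hom_\Gamma(\rH_1(Z,\Z),k)=\rH^2_\Gamma(CZ,Z;k)\longrightarrow\rH^2_\Gamma(CZ,k)=\rH^2(\Gamma,k),
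\]
which is natural in $Z$. By the construction of \eqref{eq:BS}, the map $\delta_\cB$ is the one from compactly supported to ordinary cohomology. Thus $\delta_\cB(\phi_h)\neq0$.

For $i=1,2,3$, let $O_i$ be the set of lines spanned by an integral vector congruent to $e_i$ modulo $L$. These sets are disjoint and $\Gamma$-stable. Let $Z$ be the complete tripartite graph on $O_1,O_2,O_3$. Sending the edge from $a$ to $b$ to the path $\{a,b\}$ defines a $\Gamma$-map $Z\to\cB$. By naturality of $\delta$, the pullback of $\phi_h$ to $\rH_1(Z,\Z)$ is non-zero.

The graph $Z$ is the $1$-skeleton of the join $O_1*O_2*O_3$, which is simply connected. So $\rH_1(Z,\Z)$ is generated by boundaries of triangles, and there is $(a,b,c)\in O_1\times O_2\times O_3$ with
\[
\phi([a,b,c],h)\neq0 .
\]
Let $\gamma\equiv1\pmod L$ be an integral matrix whose columns span $a,b,c$. After multiplying one column by $1-L$ if necessary, we have $\gamma\in G(\Q)^+$. The components of $h^{-1}\gamma^{-1}h$ at the primes dividing $L$ lie in $K(L)$. Let $g$ be obtained from $h^{-1}\gamma^{-1}h$ by replacing these components by $1$. Then
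\[
\res(g\phi)([e_1,e_2],h)=\phi([e_1,e_2,e_3],\gamma^{-1}h)=\phi([a,b,c],h)\neq0.\qedhere
\]
\end{proof}

\subsection{Auxiliary modular forms}\label{ss:auxiliary}

Let $\fm$ be non-Eisenstein and let $\pi$ be one of the representations of $G(\Q_\ell)$ listed in Lemma~\ref{l:thin}. Until the end of \S\ref{ss:reducible} we assume, for a contradiction, that
\begin{equation}\label{eq:assumption}
\Hom_{G(\Q_\ell)}(\pi,\rH^2(K^\ell,E)_\fm)\neq0 .
\end{equation}
This space is finite dimensional, since $\pi$ is finitely generated and the target is admissible. So it contains a non-zero map killed by $\fm$. Using (B) and \eqref{eq:BS}, and composing with a suitable linear form on $E$, we obtain a non-zero element
\[
j_0\in\cV=\Hom_{G(\Q_\ell)}(\pi,\cM_3)
\]
which is fixed by $G(\Z_q)$ for all $q\notin S$ and killed by $\fm$. The space $\cV$ is a smooth representation of $G(\A_f^\ell)$. For $q\notin S$, let $V_q\subset\cV$ be the $G(\Q_q)$-span of $j_0$. The results of \S\ref{s:euler} apply to $V_q$, and we write $R_q$ and $R'_q$ for the operators \eqref{eq:R}.

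Given $q\notin S$ and a non-zero $j\in V_q$, we now construct a two-dimensional Galois representation. Choose $v\in\pi$ with $j(v)\neq0$. The class $j(v)$ is fixed by $K(L)$ for some $L\geqslant 3$ whose set of prime divisors is $S\cup\{q\}$. Away from $S\cup\{q\}$ it has the Hecke eigenvalues of $\fm$, so by (B) its image in $\rH^2(Y_{K(L)},k)$ is non-zero. Theorem~\ref{t:restriction} provides $g$, trivial at $S\cup\{q\}$, such that $j'=gj$ satisfies $\res\circ j'\neq0$.

The components of $g$ which are integral fix $j$ and can be discarded. So $g$ is supported in a finite set $S'\supset S\cup\{q\}$, and away from $S'$ the vector $j'$ is spherical with the eigenvalues of $\fm$. Choose an open compact subgroup $J^\ell=\prod_{d\neq\ell}J_d$ of $H(\A_f^\ell)$ fixing $j'$, with $J_d=H(\Z_d)$ for $d\notin S'$ and with $J_q$ normal in $H(\Z_q)$. Then $\res\circ j'$ takes values in
\[
A=\cM_2^{J^\ell},
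\]
an admissible representation of $H(\Q_\ell)$. This is the direct sum of its generalized eigenspaces $A_\fn$ for the spherical Hecke algebra of $H$ away from $S'$. We choose $\fn$ such that the component
\begin{equation}\label{eq:r}
r:\pi\to A_\fn
\end{equation}
of $\res\circ j'$ is non-zero, and we let $\sigma$ be the representation attached to $\fn$ by (C).

\begin{lemma}\label{l:inertia}
Let $\theta$ be a $k$-valued Dirichlet character of $q$-power conductor, and let $I_q\subset\Gal_\Q$ be an inertia group at $q$.
\begin{enumerate}
\item If $H(\Z_q)$ acts on $j$ by $\theta\circ\det$, then $\sigma|_{I_q}$ is the scalar $\theta^{-1}$.
\item If the centre of $H(\Z_q)$ acts on $j$ by $\theta$, then $\det\sigma|_{I_q}=\theta^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $g_q=1$, the vectors in the image of $r$ transform at $q$ in the same way as $j$. In (1), multiplying them by the function $\theta^{-1}\circ\det$ gives $H(\Z_q)$-invariant elements of $\cM_2$. The associated Galois representation is $\sigma\otimes\theta$, which is therefore unramified at $q$. In (2), we have $\det\sigma=\omega\varepsilon^{-1}$, where $\varepsilon$ is the generalized eigencharacter of the centre of $H(\A_f)$ on $A_\fn$, and $\varepsilon$ restricts to $\theta$ on $\Z_q^\times$.
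\end{proof}

\subsection{Degeneracy spreads to all good primes}

\begin{proposition}\label{p:spread}
We have $\Wh(V_q)=0$ for every $q\notin S$.
\end{proposition}

\begin{proof}
Suppose that $\Wh(V_q)\neq0$. As $q\ne p$, there is a non-trivial smooth character $\theta:\Z_q^\times\to k^\times$. Choose $j\in V_q$ as in Lemma~\ref{l:vectors}(1) and apply the construction of \S\ref{ss:auxiliary}. We will verify the hypothesis of Proposition~\ref{p:rigid} for the non-zero map \eqref{eq:r}.

\emph{Step 1: auxiliary primes.} Let $\Gal_\infty$ be the absolute Galois group of $\Q(\mu_{p^\infty})$. It contains $I_q$. By Lemma~\ref{l:inertia}(1), and because $\rho$ is unramified at $q$, there are $\tau\in\Gal_\infty$ and $\zeta\in k^\times$ with
\begin{equation}\label{eq:tau}
\rho(\tau)=1,\qquad\sigma(\tau)=\zeta\cdot1,\qquad\zeta\neq1 .
\end{equation}
Let $\beta:\Gal_\infty\to\Z_p(1)$ be the Kummer character of $\ell$. It is non-zero, since $\Q(\ell^{1/p^2})$ is not abelian over $\Q$. Its target is torsion-free, so it remains non-zero on the open subgroup where $\rho$ and $\sigma$ are trivial. Multiplying $\tau$ by an element of this subgroup, we may assume that \eqref{eq:tau} holds and that $\beta(\tau)$ has finite valuation $e$.

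Let $n>e$. By the Chebotarev density theorem there is a prime $d\notin S'$ whose Frobenius is conjugate to $\tau$ on the compositum of $\Q(\mu_{p^n},\ell^{1/p^n})$ and the fields cut out by $\rho$ and $\sigma$. Then $d\equiv1\pmod{p^n}$, and $\ell^{(d-1)/p^n}$ has order $p^{n-e}$ modulo $d$. Let $\Delta$ be the largest quotient of $\F_d^\times$ of $p$-power order. The class $z\in\Delta$ of $\ell$ has order
\[
M\geqslant p^{n-e}.
\]
Moreover, \eqref{eq:R} and \eqref{eq:tau} give $R_d\equiv(\zeta-1)^6\pmod\fn$. Hence $R_d$ is invertible on $A_\fn$.

\emph{Step 2: deformation of $r$.} Let $\kappa$ be the composite $\A_f^\times\to\A_f^\times/\Q_{>0}=\widehat\Z^\times\to\F_d^\times\to\Delta$. For $h\in H(\Q_\ell)$ we have
\begin{equation}\label{eq:reciprocity}
\kappa(\det h)=z^{-\val\det h}.
\end{equation}
Apply Theorem~\ref{t:local}(1) to the $G(\Q_d)$-span of $j'$. We get $\xi\in\cV$, fixed by $J_d^\kappa$ and by the other factors of $J^\ell$, with $\sum_{u\in J_d/J_d^\kappa}u\xi=R_d^2j'$. The function $\kappa\circ\det$ on $H(\A_f)$ is left invariant under $H(\Q)^+$, so multiplication by it maps $\cM_2$ to $\cM_2\otimes k[\Delta]$. For $v\in\pi$ define
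\[
F(v)=\sum_{u\in J_d/J_d^\kappa}u\cdot\big(\res(\xi(v))\cdot(\kappa\circ\det)\big)\in A\otimes k[\Delta].
\]
By \eqref{eq:reciprocity} we have $F(hv)=z^{\val\det h}\,hF(v)$ for $h\in H(\Q_\ell)$. The augmentation $k[\Delta]\to k$ sends $F(v)$ to $R_d^2\res(j'(v))$.

Now project to $A_\fn$ and apply $R_d^{-2}$. Both operations commute with $H(\Q_\ell)$. Then apply the $k[\langle z\rangle]$-linear map $k[\Delta]\to k[\langle z\rangle]$ which sends a set of coset representatives to $1$. This map respects augmentations, and $k[\langle z\rangle]=k[z]/(z-1)^M$ because $M$ is a power of $p$. The result is a map $F_M$ as in Proposition~\ref{p:rigid}, lifting $r$.

As $n$ is arbitrary, $M$ is unbounded. Since $\pi$ is thin, Proposition~\ref{p:rigid} gives $r=0$, a contradiction.
\end{proof}

\subsection{Reducibility of the Galois representation}\label{ss:reducible}

\begin{proposition}\label{p:reducible}
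Assumption \eqref{eq:assumption} contradicts the irreducibility of $\rho$.
\end{proposition}

\begin{proof}
Apply the construction of \S\ref{ss:auxiliary} to any $q$ and $j$. For $d\notin S'$, the vector $j'$ is obtained from $j_0$ by an operator commuting with $G(\Q_d)$. So every element of the spherical Hecke algebra of $H(\Q_d)$ which kills $j_0$ also kills $r$, and hence lies in $\fn$. By Proposition~\ref{p:spread} and Theorem~\ref{t:local}(2), we get $R_d,R'_d\in\fn$. By the Chebotarev density theorem,
\begin{equation}\label{eq:common}
\text{for all $\tau\in\Gal_\Q$, each of $\sigma(\tau)$ and $\omega(\tau)\sigma(\tau)$ shares an eigenvalue with $\rho(\tau)$.}
\end{equation}

Suppose first that $V_d^1=0$ for all $d\notin S$. The same reasoning, applied to Theorem~\ref{t:local}(3), shows that the characteristic polynomial of $\omega(\tau)\sigma(\tau)$ divides that of $\rho(\tau)$ for all $\tau$. By the Brauer--Nesbitt theorem, $\rho$ is the sum of $\sigma\otimes\omega$ and the character $\det\rho/\det(\sigma\otimes\omega)$. This is a contradiction.

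So $V_q^1\neq0$ for some $q\notin S$. Take $j\in V_q$ as in Lemma~\ref{l:vectors}(2), with $\theta$ of order greater than $3$. The normal subgroup $\Pi=\ker\rho\cap\ker\omega$ contains $I_q$, so by Lemma~\ref{l:inertia}(2) the character $\det\sigma$ takes more than three values on $\Pi$. By \eqref{eq:common}, every element of $\sigma(\Pi)$ has the eigenvalue $1$. The restriction $\sigma|_\Pi$ is semisimple, so it is $1\oplus\det\sigma$. Its fixed line is stable under $\Gal_\Q$. Therefore
\[
\sigma=\chi\oplus\chi',\qquad\chi|_\Pi=1,\qquad|\chi'(\Pi)|>3 .
\]
Given $\tau\in\Gal_\Q$, choose $\nu\in\Pi$ such that $\chi'(\tau\nu)$ is not an eigenvalue of $\rho(\tau\nu)=\rho(\tau)$. Then \eqref{eq:common} shows that $\chi(\tau)$ is one. The same argument applies to $\omega\sigma$. After twisting $\rho$ by $\chi^{-1}$, we conclude that
\begin{equation}\label{eq:eigenvalues}
\text{$1$ and $\omega(\tau)$ are eigenvalues of $\rho(\tau)$ for all $\tau\in\Gal_\Q$.}
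\end{equation}

Assume that $p$ is odd, and let $\rho'=1\oplus\omega\oplus\omega^{-1}\det\rho$. By \eqref{eq:eigenvalues}, the matrices $\rho(\tau)$ and $\rho'(\tau)$ have the same characteristic polynomial whenever $\omega(\tau)\neq1$. Hence
\[
\rho\oplus(\rho'\otimes\omega)\qquad\text{and}\qquad(\rho\otimes\omega)\oplus\rho'
\]
have the same characteristic polynomial at every $\tau$, and are isomorphic. Since $\rho$ is irreducible, we get $\rho\cong\rho\otimes\omega$, and so $\omega^3=1$. But $\omega$ takes the value $-1$.

Assume finally that $p=2$. An element of $\Pi'=\ker\det\rho$ has eigenvalues of the form $1,a,a^{-1}$, so the semisimple representation $\rho|_{\Pi'}$ is self-dual. As its dimension is odd, it has a self-dual irreducible constituent of odd dimension. Such a constituent is trivial, by Fong's lemma: its invariant bilinear form $B$ is symmetric by Schur's lemma and cannot be alternating, so $x\mapsto B(x,x)^{1/2}$ is a non-zero invariant linear form. Thus $\rho$ has non-zero $\Pi'$-invariants. Being irreducible, it factors through the abelian group $\Gal_\Q/\Pi'$, which is absurd.
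\end{proof}

\subsection{Proof of Theorem \ref{t:main} and Corollary \ref{c:raising}}

By Proposition~\ref{p:reducible}, none of the representations in Lemma~\ref{l:thin} has a non-zero map to $\rH^2(K^\ell,E)_\fm$. This proves part (2) of the theorem and the first assertion of part (1).

Let $\ell\neq p$. By Poincar\'e duality and (B), the admissible representation $\rH^3(K^\ell,E)_\fm$ is the contragredient of $\rH^2(K^\ell,E^\vee)_{\fm^\vee}$, where $\rho_{\fm^\vee}=\rho_\fm^\vee\otimes\omega^2$ is again irreducible. An irreducible $k$-representation of $G(\Q_\ell)$ is generic if and only if its contragredient is, by the classification in \cite{vigneras,MiS}. The assertion about quotients follows.

For the corollary, let $\mathcal{U}_\lambda$ be the universal unramified module. By Moss \cite[Thms.~1.2 and 1.3]{moss}, it has the same Jordan--H\"older factors as the unramified principal series attached to $\lambda$. Exactly one of them is generic, and it is the only irreducible subrepresentation of $\mathcal{U}_\lambda$. So no proper quotient of $\mathcal{U}_\lambda$ has a generic constituent. The span of $\phi$ is a non-zero quotient of $\mathcal{U}_\lambda$, and its irreducible subrepresentations are generic by Theorem~\ref{t:main}. It is therefore equal to $\mathcal{U}_\lambda$.\qed

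\end{document}
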